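\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{assumpA}{Assumption A}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\WW}{\mathbb W}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\se}{\operatorname{se}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
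\newcommand{\cT}{\mathcal T}

\title{The Bernstein--von Mises theorem up to the critical dimension $n/\log n$\\ via a prior that removes bias to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Bernstein--von Mises theorem (BvM) allows credible sets to be read as confidence sets. For generalized linear models with $d$ coefficients and $n$ observations it is known when $d^2\ll n$, and past this point flat-prior credible intervals can lose all coverage. We show that the barrier is due to the prior, and that the critical dimension is $n/\log n$. For every canonical model with scalar responses and bounded linear predictors, and every design whose maximal leverage $h$ is at most $c/\log n$, we construct one prior that depends neither on the responses nor on the target of inference. The bias of its posterior mean is at most $e^{-c/h}$ standard errors in every direction. Every $q$-dimensional posterior marginal is within $C\sqrt{qh}$, in expected total variation, of the efficiently centered Gaussian, and the whole posterior can be coupled to that Gaussian with relative error $O(\sqrt h)$ in every direction. For balanced designs the condition reads $d\le cn/\log n$. In logistic regression, no prior gives the conclusion for all balanced designs once $d\ge Cn/\log n$. The prior is an approximate solution of a nonlinear backward heat equation. Its leading term is the squared Jeffreys prior, which by itself suffices for $d\ll n^{3/4}$.
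\end{abstract}

\section{Introduction}

Consider independent responses from a canonical generalized linear model (GLM),
\begin{equation}\label{model}
Y_i\sim\exp\big(y\,x_i^\top\theta-\psi(x_i^\top\theta)\big)\,\nu(dy),\qquad i=1,\dots,n,
\end{equation}
with fixed covariates $x_i\in\R^d$ and true parameter $\theta^*$. Put $S=\sum_iY_ix_i$ and $\Psi(\theta)=\sum_i\psi(x_i^\top\theta)$. The Fisher information is $F(\theta)=\nabla^2\Psi(\theta)$, and we write $F=F(\theta^*)$. In fixed dimension, the Bernstein--von Mises theorem (BvM) says that the posterior $\pi_n$ satisfies
\begin{equation}\label{bvm}
\pi_n\approx\gamma^*:=\mathcal N(\theta^\circ,F^{-1}),\qquad \theta^\circ:=\theta^*+F^{-1}\big(S-\nabla\Psi(\theta^*)\big);
\end{equation}
see \cite[Chapter 10]{vdv}. Here $\theta^\circ$ is the common first-order expansion of all efficient estimators. The statement concerns both the shape of the posterior and its location relative to $\theta^*$. Both are needed to conclude that credible intervals are efficient confidence intervals.

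How large may $d$ be? Early results in growing dimension required at least $d^3\ll n$ \cite{ghosal,spok,panov}. Katsevich \cite{kat} reduced this to $d^2\ll n$, which matches Portnoy's condition for the maximum likelihood estimator \cite{portnoy}. Much more is now known about shape: for densities proportional to $e^{-nf}$, with dimension-free bounds on the derivatives of $f$, the work \cite{katkat} gives explicit approximations for $d$ up to any power of $n$ below one. Location is a different matter. Under a flat prior, the posterior of a single linear contrast can be displaced by about $d/\sqrt n$ standard errors, and its credible intervals then miss the truth (Example~\ref{ex:flat}). No improvement in the approximation of that posterior can repair this.

One is therefore led to ask whether \emph{any} prior gives valid and efficient inference on all contrasts when $d\gg\sqrt n$, and if so, up to what dimension. We show that such a prior exists, and we determine the limiting dimension up to a constant factor.

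\subsection{Design dependence}
Let $X$ be the $n\times d$ matrix with rows $x_i^\top$, assumed of rank $d$. Our bounds depend on it only through the maximal leverage
\[
h=\max_i\,x_i^\top(X^\top X)^{-1}x_i\in[d/n,1].
\]
We call a design \emph{balanced} if $h=O(d/n)$. The benchmark is Huber's theorem \cite{huber}: in linear regression with non-Gaussian errors, all least squares contrasts are asymptotically normal if and only if $h\to0$. Our condition, $h\log n\le c$, is stronger by one logarithm, and that logarithm is needed.

\subsection{Main contributions}
Suppose the true linear predictors lie in a known compact interval and $h\log n\le c$. We construct a proper prior $\pi_0$ such that, for every $q$ and every $q\times d$ matrix $A$,
\begin{equation}\label{intro-main}
\E\,\TV(A_\#\pi_n,A_\#\gamma^*)\le C\sqrt{qh}.
\end{equation}
For balanced designs the right side is of order $\sqrt{qd/n}$. At $q=d$ this is the rate $\sqrt{d^2/n}$ of \cite{kat}. For fixed $q$ it tends to zero throughout $d\le cn/\log n$. In more detail:
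\begin{itemize}
\item Theorem~\ref{thm:main} gives \eqref{intro-main}, a coupling of the full $d$-dimensional posterior with $\gamma^*$, and the bound $e^{-c/h}$ on the bias of the posterior mean. It is nonasymptotic, and assumes neither sparsity nor a random design.
\item Every one-sided credible bound has coverage error $O(\sqrt h\log(1/h))$. Simultaneous credible bands, for instance for all $n$ linear predictors, are asymptotically exact when $h\log^7n\to0$ (Corollary~\ref{cor:cover}).
\item The prior is given by a series. For balanced designs, keeping $m$ terms gives the marginal BvM for $d\ll n^{(2m+1)/(2m+2)}$. The case $m=0$ is the flat prior, and $m=1$ is the prior $\det F(\theta)$ (Corollary~\ref{cor:finite}).
\item For logistic regression with Gaussian design, the marginal BvM holds for $d\le n^{1-\varepsilon}$ (Corollary~\ref{cor:gauss}).
\item There are balanced logistic designs with $d\asymp n/\log n$ for which \eqref{intro-main} fails at $q=1$ under every prior (Proposition~\ref{prop:lower}).
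\end{itemize}
Unlike \cite{kat}, we treat only scalar responses. Sharpness refers to the worst case over designs, and we do not study the cost of computing the higher terms of the prior.

\subsection{Proof via a backward heat flow}
The following heuristic motivates the construction but is not used in the proofs. Suppose $S$ had a smooth Lebesgue density $e^{\theta^\top s-\Psi(\theta)}g(s)$. Integration by parts would show that $-\nabla\log g(S)$ is unbiased for $\theta$. By Tweedie's formula \cite{efron}, this estimator is the posterior mean exactly when the prior predictive density of $S$ is constant. That is the requirement by which Bayes defended his prior for the binomial model \cite{stigler}. Finding such a prior means inverting two Laplace transforms, first from $e^\Psi$ to $g$ and then from $1/g$ to the prior. After completing a square, each inversion is a backward heat equation.

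In logistic or Poisson regression there is no such density, and the equations are ill posed in any case. We solve them as formal series, in coordinates where the state is the posterior mean. The proof then has three steps.
\begin{enumerate}
\item In a suitable tensor norm, the $k$th term has size $(Ch)^kk!$. Truncation at $k\asymp1/h$ therefore leaves an error $e^{-c/h}$, up to powers of $n$.
\item The second flow represents the posterior, up to this error, as the endpoint of a martingale. The martingale starts at the root of a penalized score equation.
\item The first flow makes this root unbiased. We prove this as an identity of power series, and control the series by adding to the data a complex noise all of whose moments vanish.
\end{enumerate}

Several tools are borrowed. The flow is the Legendre transform of the Polchinski equation, known in physics as Wetterich's equation \cite{wetterich}. The martingale is that of stochastic localization and the F\"ollmer process \cite{bbd,lehec}, and our entropy estimate follows \cite{emz}. The tensor norm is suggested by the graph sum bounds of \cite{mingo}, and the weights used to sum the series are of the type introduced in \cite{bk}. The complex noise comes from the probabilistic representation of the Bernoulli numbers; see \cite{dmv}. The lower bound uses moment matching as in \cite{lns}.

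\subsection{Other related works}
The closest antecedent of our prior is Hartigan's asymptotically unbiased prior \cite{hartigan}, developed further in \cite{miyata,sakai}. In canonical GLMs it equals $\det F(\theta)$, and it removes the $O(1/n)$ bias of the posterior mean in fixed dimension \cite{miyata}. Firth's penalty \cite{firth} does the same for the mode. These are the first terms of our two flows. Priors that remove the leading incidental parameter bias in panel models are studied in \cite{arellano,yan}. On posterior bias in semiparametric problems, and on priors tailored to one functional, see \cite{castillo,ritov}.

On the frequentist side, the jackknife restores $\sqrt n$-normality for functionals of $Z$-estimators when $n\gtrsim d^{3/2}$ \cite{lin}. Corrections of arbitrary order are developed in \cite{kolt} for smooth functionals and in \cite{bjw} for likelihood models with nuisance parameters. These are not posterior procedures. For a BvM in sparse GLMs see \cite{lilu}. When $d$ is proportional to $n$, the design is Gaussian and the prior is a product, posterior marginals are Gaussian tilts of the prior and the classical conclusion fails \cite{saenz}.

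\subsection*{Organization}
Section~\ref{sec:prior} constructs the prior and describes its posterior for fixed data. Section~\ref{sec:bvm} states and proves the BvM. Section~\ref{sec:app} gives applications and Section~\ref{sec:sharp} proves sharpness. The proofs of the three supporting propositions are in the appendices.

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm on $\R^d$ or $\CC^d$, $\|\cdot\|$ for the operator norm, and $e_1,\dots,e_d$ for the standard basis. Transposition does not conjugate. We set
\[
|v|_X=\max_i|x_i^\top v|,\qquad \se(u)=(u^\top F^{-1}u)^{1/2}.
\]
The $L^p$ norm of a random variable, or of the length of a random vector, is $\|\cdot\|_p$. The image of a measure $\pi$ under $A$ is $A_\#\pi$. For a matrix-valued function $Q$, we regard $\nabla^jQ$ as a $j$-linear map with matrix values.

\section{The prior and its posterior}\label{sec:prior}

\subsection{Set-up}
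\begin{assumpA}
We are given $L\ge2$, a compact interval $J$, and an open interval $J'$ of length at most $L$ that contains the open $1/L$-neighborhood of $J$. The interval $J'$ lies in the natural parameter space, and on it $\psi''\ge1/L$ and $|\psi^{(j)}|\le L^jj!$ for all $j\ge2$.
\end{assumpA}
Since $\psi$ is analytic, this holds for some $J'$ and $L$ whenever $\nu$ is not a point mass and $J$ is interior to the natural parameter space. Define
\[
\Theta^*=\{\theta:x_i^\top\theta\in J\ \forall i\},\qquad \Theta=\{\theta:x_i^\top\theta\in J'\ \forall i\}.
\]
The truth lies in $\Theta^*$ and the prior is supported on $\Theta$.

The letters $c,C$ denote positive constants that depend only on $L$ and may change from line to line. Each is bounded above and below by absolute powers of $L$; this is used only in Section~\ref{sec:gauss}. We always assume $n\ge2$ and
\begin{equation}\label{cond}
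h\log n\le c_*,
\end{equation}
where $c_*$ is chosen after all other constants. A quantity is \emph{negligible}, and is denoted by $\eta$, if it is at most $Cn^ae^{-c/h}$ with $a$ absolute. Under \eqref{cond}, $h$ is as small as we need, and each negligible quantity below is at most $e^{-c/h}$ for a smaller $c$. Note that $d\le n$ and $1/h\le n$.

We rescale the responses so that $\psi''\le1$ on $J'$, which replaces $L$ by a power of itself. We also reparametrize linearly so that $X^\top X=I$. The conclusions of our theorem are unaffected by these changes. From now on,
\begin{equation}\label{normal}
\sum_ix_ix_i^\top=I,\qquad |x_i|^2\le h,\qquad L^{-1}I\preceq F(\theta)\preceq I\ \text{ on }\Theta,\qquad \operatorname{diam}\Theta\le L\sqrt n.
\end{equation}

\subsection{Construction}
Put
\[
U_0(\theta)=\Psi(\theta)-\tfrac12|\theta|^2,\qquad Q_0=\nabla^2U_0=F(\cdot)-I,\qquad \Lambda_t(Q)=\tfrac12\tr\big[Q(I+tQ)^{-1}\big].
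\]
\begin{defn}\label{def:prior}
Define formal power series $U^\epsilon=\sum_{k\ge0}\epsilon^kU_k(t,\theta)$ and $W^\epsilon=\sum_{k\ge0}\epsilon^kW_k(t,\theta)$, for $t\in[0,1]$ and $\theta\in\Theta$, by
\begin{equation}\label{flow}
U^\epsilon(t)=U_0-\epsilon\int_0^t\Lambda_\tau(\nabla^2U^\epsilon(\tau))\,d\tau,\qquad
W^\epsilon(t)=U^\epsilon(1)-\epsilon\int_t^1\Lambda_\tau(\nabla^2W^\epsilon(\tau))\,d\tau.
\end{equation}
The \emph{prior of order $m$} is
\[
\pi_0^{(m)}(\theta)\propto\exp\Big(-\sum_{k=1}^mW_k(0,\theta)\Big)\one_\Theta(\theta).
\]
Let $K=\lfloor c_0/h\rfloor$, where the small constant $c_0$ is fixed in Appendix~\ref{app:center}. We set $\pi_0=\pi_0^{(K)}$, $U=\sum_{k\le K}U_k$ and $W=\sum_{k\le K}W_k$.
\end{defn}
We have $W_0=U_0$, and $I+tQ_0$ is invertible, so \eqref{flow} determines each coefficient from the earlier ones. Note that $W(1,\cdot)=U(1,\cdot)$.

\begin{example}[The first two terms]
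Direct integration gives $U_1=-\frac12\log\det(I+tQ_0)$ and $U_1+W_1=-\log\det F(\theta)$. At $t=1$ the first of these is Firth's penalty. Using $\int_0^1(I+tQ_0)^{-2}dt=F(\theta)^{-1}$, one finds that on $\Theta$
\[
\pi_0^{(1)}(\theta)\propto\det F(\theta),\qquad
\pi_0^{(2)}(\theta)\propto\det F(\theta)\,\exp\Big(-\tfrac12\tr\big[F(\theta)^{-1}\nabla^2\log\det F(\theta)\big]\Big).
\]
\end{example}

Each step of \eqref{flow} takes a trace, which in the usual operator norms can cost a factor $d$. In the following norm it gains a factor $h$.

\begin{defn}[Chain norm]
A \emph{link} is a map $v\mapsto D(v)=\diag(x_{i_1}^\top v,\dots,x_{i_m}^\top v)$, with any $m$ and any indices, repetitions allowed. A \emph{chain} is a $j$-linear map $(\CC^d)^j\to\CC^{d\times d}$ which, after a permutation of its arguments, has the form
\[
T[v_1,\dots,v_j]=A_0D_1(v_1)A_1\cdots D_j(v_j)A_j,
\]
with links $D_l$ and complex matrices $A_l$ satisfying $\|A_l\|\le1$. For any $j$-linear map $T$, let $\|T\|_\ch$ be the infimum of $\sum|c_l|$ over finite representations $T=\sum c_lT_l$ by chains.
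\end{defn}
This is finite because the $x_i$ span $\R^d$. It is a norm, equal to the operator norm when $j=0$, and
\begin{equation}\label{chain-sup}
\|T[v_1,\dots,v_j]\|\le\|T\|_\ch\,|v_1|_X\cdots|v_j|_X.
\end{equation}
With $D(v)=\diag(Xv)$ we have $\nabla^jQ_0[v_1,\dots,v_j]=X^\top\diag(\psi^{(j+2)}(x_i^\top\theta))D(v_1)\cdots D(v_j)X$ for $j\ge1$. Hence $\|\nabla^jQ_0\|_\ch\le C^jj!$ for all $j\ge0$.

We also need $U_k$ at complex times. By induction, $U_k$ is holomorphic in $t\in\CC\setminus[(1-1/L)^{-1},\infty)$ and is $O(t^k)$ at $t=0$. Put
\begin{equation}\label{tz}
t(z)=1-(1-z^2)^2,\qquad \rho=\big(1+\tfrac1{4L}\big)^{1/6},\qquad \cT=\{\tau\,t(z):0\le\tau\le1,\ |z|\le\rho^3\}\supset[0,1].
\end{equation}
For $0\le a\le1-1/L$ and $|z|\le\rho^3$,
\[
|1-a\,t(z)|=\prod_\pm\big|\sqrt a\pm i\sqrt{1-a}-\sqrt a\,z^2\big|\ge(1-\sqrt a\,|z|^2)^2\ge(4L)^{-2}.
\]
Thus $\cT$ avoids the slit, and $\|(I+tQ_0)^{-1}\|\le16L^2$ on $\cT\times\Theta$.

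\begin{prop}[Size of the coefficients]\label{prop:size}
Let $V_k$ be $U_k(t,\cdot)$ with $t\in\cT$, or $W_k(t,\cdot)$ with $t\in[0,1]$. There is a constant $C_1$ such that on $\Theta$, for all $k\ge1$ and $j\ge0$,
\[
\|\nabla^j(\nabla^2V_k)\|_\ch\le C_1^jj!\,(C_1h)^kk!,\qquad |\nabla V_k|\le\sqrt{d/h}\,(C_1h)^kk!.
\]
\end{prop}
The proof is in Appendix~\ref{app:size}. We require $c_0\le1/(2eC_1)$, so that the numbers $(eC_1h)^kk!$ at least halve at each step up to $k=K$. Then for $V=U(t,\cdot)$ or $V=W(t,\cdot)$,
\begin{equation}\label{trunc}
\|\nabla^2V-Q_0\|\le Ch,\qquad \|\nabla^j(\nabla^2V)\|_\ch\le C^{j+1}j!,\qquad |\nabla V-\nabla U_0|\le C\sqrt{dh},
\end{equation}
with constants independent of $c_0$. The same bounds hold for $\sum_{k\le K}\epsilon^kV_k$ when $\epsilon\in\CC$ and $|\epsilon|\le e$.

\subsection{A martingale representation of the posterior}
When $S=s$, the posterior is
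\begin{equation}\label{post}
\pi(\theta\mid s)\propto\exp\big(-W(0,\theta)-\tfrac12|\theta-s|^2\big)\one_\Theta(\theta).
\end{equation}
We use this definition for all $s\in\R^d$. By \eqref{trunc}, the negative log density has Hessian at least $I/(2L)$ on the convex set $\Theta$. By Caffarelli's theorem \cite{caff}, $\pi=\pi(\cdot\mid s)$ is therefore a $\sqrt{2L}$-Lipschitz image of a standard Gaussian. The Gaussian $L^1$ Poincar\'e inequality \cite{pisier} then gives
\begin{equation}\label{cheeger}
\int|f-\pi(f)|\,d\pi\le C\int|\nabla f|\,d\pi\qquad\text{for Lipschitz }f.
\end{equation}
Taking $f=e^g$, we get
\begin{equation}\label{tilt}
\TV\big(e^g\pi/\pi(e^g),\,\pi\big)\le C\sup_\Theta|\nabla g|.
\end{equation}

\begin{prop}\label{prop:mart}
Let $\theta^*\in\Theta^*$, $|\phi-\theta^*|_X\le1/(4L)$ and $s=\phi+\nabla U(1,\phi)$. On some filtered probability space there are a Brownian motion $(B_r)_{r\le1}$, a stopping time $T\le1$ and a continuous adapted process $(a_r)_{r\le T}$ in $\Theta$ such that
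\[
a_0=\phi,\qquad da_r=P_r\,dB_r+\mu_r\,dr,\qquad P_r=\big(I+(1-r)\nabla^2W(1-r,a_r)\big)^{-1},
\]
and
\[
|\mu_r|\le\eta,\qquad \PP(T<1)\le\eta,\qquad \TV\big(\mathrm{Law}(a_T),\pi(\cdot\mid s)\big)\le\eta.
\]
The construction is measurable in $\phi$.
\end{prop}
See Appendix~\ref{app:mart}. The idea is that each linear predictor $x_i^\top a_r$ has quadratic variation $O(h)$. Under \eqref{cond}, none of the $n$ predictors leaves the region where the series is controlled.

\section{From the flow to Bernstein--von Mises}\label{sec:bvm}

\subsection{Statement}
Let $\pi_n=\pi(\cdot\mid S)$ be the posterior under $\pi_0$, and let $\bar\theta$ be its mean. Recall $\theta^\circ$ and $\gamma^*$ from \eqref{bvm}.

\begin{theorem}[Nonasymptotic BvM]\label{thm:main}
Under Assumption A there are constants $c_0,c_*,c,C$ such that the following holds for every design with $h\log n\le c_*$. The posterior $\pi_n$ is log-concave for all data, and for every $\theta^*\in\Theta^*$:
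\begin{enumerate}
\item[(a)] For every $q\ge1$ and every $q\times d$ matrix $A$,
\[
\E\,\TV(A_\#\pi_n,A_\#\gamma^*)\le C\sqrt{qh}.
\]
\item[(b)] There are random vectors $\vartheta$ and $\vartheta'$, with conditional laws $\pi_n$ and $\gamma^*$ given the data, such that $\E(\vartheta-\vartheta')(\vartheta-\vartheta')^\top\preceq ChF^{-1}$. Moreover, for all $u\in\R^d$ and $1\le\lambda\le c/h$,
\[
\PP\big(|u^\top(\vartheta-\vartheta')|>C\lambda\sqrt h\,\se(u)\big)\le Ce^{-\lambda}.
\]
The same tail bound holds with $\bar\theta-\theta^\circ$ in place of $\vartheta-\vartheta'$.
\item[(c)] For all $u\in\R^d$, $\ |\E\,u^\top\bar\theta-u^\top\theta^*|\le e^{-c/h}\se(u)$.
\end{enumerate}
\end{theorem}

\subsection{An unbiased center}
Proposition~\ref{prop:mart} locates the posterior at the solution of $\phi+\nabla U(1,\phi)=S$. The next result, proved in Appendix~\ref{app:B}, gives the sampling behavior of an approximate solution. This solution depends on $\theta^*$ and serves only as a device in the proof.

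\begin{prop}\label{prop:center}
Let $\theta^*\in\Theta^*$ and let $Z\sim\mathcal N(0,I)$ be independent of the data. There are a random vector $\phi$ and an event $\cE$, both determined by $(S,Z)$, such that $\PP(\cE^c)\le\eta$ and:
\begin{enumerate}
\item[(i)] $\E\phi=\theta^*$.
\item[(ii)] On $\cE$, $\ |\phi-\theta^*|_X\le1/(4L)$ and $|\phi+\nabla U(1,\phi)-S|\le\eta$.
\item[(iii)] For unit $u$, $\ \|u^\top(\phi-\theta^\circ)\|_2\le C\sqrt h$, and $\PP(|u^\top(\phi-\theta^\circ)|>C\lambda\sqrt h)\le Ce^{-\lambda}$ for $1\le\lambda\le c/h$.
\item[(iv)] $\|\one_\cE\,x_i^\top(\phi-\theta^*)\|_p\le C\sqrt{ph}$ for all $i$ and all $p\ge2$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem~\ref{thm:main}}
Log-concavity was noted after \eqref{post}. By \eqref{normal}, $\se(u)$ is comparable to $|u|$, so we take $|u|=1$.

Condition on the data and $Z$. On $\cE$, run the process of Proposition~\ref{prop:mart} from $\phi$. Off $\cE$, take any Brownian motion $B$ and put $T=0$. By (ii), and by \eqref{tilt} with $g$ linear, on $\cE$ the conditional law of $a_T$ is within $\eta$ of $\pi_n$ in total variation. Let $Q^*=F-I$ and
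\[
P_r^*=(I+(1-r)Q^*)^{-1},\qquad H_r=P_r^*\big(Q^*-\nabla^2W(1-r,a_r)\big)P_r\,\one_{r<T}.
\]
Then $P_r-P_r^*=(1-r)H_r$ for $r<T$. Define
\[
\vartheta'=\theta^\circ+\int_0^1P_r^*\,dB_r,\qquad M_r=\phi-\theta^\circ+\int_0^rH_{r'}\,dB_{r'}+\mu_r\one_{r<T},\qquad \tilde\vartheta=\vartheta'+\int_0^1M_r\,dr.
\]
Since $\int_0^1(P_r^*)^2dr=F^{-1}$, the conditional law of $\vartheta'$ is $\gamma^*$. Integration by parts shows that $\tilde\vartheta=a_1$ on $\{T=1\}$. By maximal coupling there is a vector $\vartheta$ with conditional law $\pi_n$ and $\PP(\vartheta\ne\tilde\vartheta)\le\eta$.

To bound $H_r$, put $v=P_r^*u$, which is deterministic. By \eqref{trunc} and the formula $F(\theta)=X^\top\diag(\psi''(x_i^\top\theta))X$,
\[
|H_r^\top u|^2\le Ch^2+C\sum_i(x_i^\top v)^2\big(x_i^\top(a_r-\theta^*)\big)^2\one_{r<T}.
\]
The martingale part of $x_i^\top a_r$ has quadratic variation at most $Ch$. With (iv), this gives $\|\one_{r<T}\,x_i^\top(a_r-\theta^*)\|_p\le C\sqrt{ph}$. Since $\sum_i(x_i^\top v)^2\le C$, Minkowski's inequality gives $\|H_r^\top u\|_p\le C\sqrt{ph}$. The Burkholder--Davis--Gundy inequality for continuous martingales has constant $O(\sqrt p)$, so
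\begin{equation}\label{bdg}
\Big\|u^\top\int_0^rH\,dB\Big\|_p\le Cp\sqrt h\qquad(p\ge2).
\end{equation}
Together with (iii), this yields $\E(u^\top M_r)^2\le Ch$.

\emph{Part (a).} We may assume $A$ has orthonormal rows. Then
\[
A\tilde\vartheta=A\theta^\circ+A\int_0^1P_r^*(dB_r+v_r\,dr),\qquad v_r=(P_r^*)^{-1}A^\top AM_r.
\]
For an adapted drift $v$, the relative entropy of the law of $B+\int v\,dr$ with respect to Wiener measure is at most $\frac12\E\int|v_r|^2dr$ \cite[Proposition 1]{lehec}. Apply this conditionally on the data and $Z$, followed by the data processing, Pinsker and Jensen inequalities. We obtain
\[
\E\,\TV(A_\#\pi_n,A_\#\gamma^*)\le\eta+C\Big(\int_0^1\E|AM_r|^2dr\Big)^{1/2}\le C\sqrt{qh}.
\]

\emph{Part (b).} Both bounds hold for $\tilde\vartheta-\vartheta'$, by (iii) and \eqref{bdg}. The event $\{\vartheta\ne\tilde\vartheta\}$ has negligible probability and $\|\vartheta-\vartheta'\|_4\le C\sqrt n$, so they hold for $\vartheta-\vartheta'$. On $\cE$, the conditional mean of $a_T$ is within $\eta$ of $\phi$. As $\operatorname{diam}\Theta\le L\sqrt n$, it follows that $|\bar\theta-\phi|\le\eta$ on $\cE$. The tail bound for $\bar\theta-\theta^\circ$ now follows from (iii).

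\emph{Part (c).} We also have $\|\bar\theta-\phi\|_2\le C\sqrt n$. Hence $\E|\bar\theta-\phi|\le\eta$, and (i) completes the proof.\qed

\section{Applications}\label{sec:app}

\subsection{Coverage of credible intervals and bands}
\begin{corollary}\label{cor:cover}
In the setting of Theorem~\ref{thm:main}, the following hold uniformly over $\theta^*\in\Theta^*$.
\begin{enumerate}
\item[(i)] For $u\ne0$ and $\alpha\in(0,1)$, the posterior $\alpha$-quantile $q_\alpha$ of $u^\top\theta$ satisfies
\[
|\PP(u^\top\theta^*\le q_\alpha)-\alpha|\le C\sqrt h\log(1/h).
\]
\item[(ii)] Let $u_1,\dots,u_N$ satisfy $u_l^\top(X^\top X)^{-1}u_l=1$, and let $R$ be the posterior $(1-\alpha)$-quantile of $\max_l|u_l^\top(\theta-\bar\theta)|$. If $L$ is fixed and $h\log^7(nN)\to0$, then
\[
\PP\big(\max_l|u_l^\top(\theta^*-\bar\theta)|\le R\big)\to1-\alpha.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Use Theorem~\ref{thm:main}(b) with $\lambda=\log(1/h)$, and Markov's inequality. With probability $1-C\sqrt h$, the laws of $u^\top\theta$ under $\pi_n$ and $\gamma^*$ are within $C\sqrt h\log(1/h)$ in Kolmogorov distance. The distribution function of the latter, evaluated at $u^\top\theta^*$, is $\Phi(u^\top(\theta^*-\theta^\circ)/\se(u))$. This variable is uniform up to Kolmogorov distance $C\sqrt h$ by the Berry--Esseen theorem, because $|u^\top F^{-1}x_i|\le C\sqrt h\,\se(u)$.

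(ii) Take $\lambda=2\log(nN)$ in (b). The maxima over $l$ of $|u_l^\top(\vartheta-\vartheta')|$ and $|u_l^\top(\bar\theta-\theta^\circ)|$ are then $O_\PP(\sqrt h\log(nN))$. Let $G\sim\mathcal N(0,F^{-1})$. By Nazarov's inequality \cite[Lemma A.1]{cck}, $\max_l|u_l^\top G|$ has a density bounded by $C\sqrt{\log(2N)}$, so errors of this size do not affect probabilities in the limit. Finally, \cite[Proposition 2.1]{cck} applies to the independent summands $\sqrt n\,(u_l^\top F^{-1}x_i)(Y_i-\E Y_i)$ with $B_n=C\sqrt{nh}$. It bounds the Kolmogorov distance between $\max_l|u_l^\top(\theta^\circ-\theta^*)|$ and $\max_l|u_l^\top G|$ by $O((h\log^7(nN))^{1/6})$.
\end{proof}

\subsection{Priors of finite order}
\begin{corollary}\label{cor:finite}
Let $0\le m\le K$, and let $\pi_n^{(m)}$ be the posterior under $\pi_0^{(m)}$. For all data,
\[
\TV(\pi_n^{(m)},\pi_n)\le C^{m+1}(m+1)!\,\sqrt{d\,h^{2m+1}}.
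\]
Hence Theorem~\ref{thm:main}(a) and Corollary~\ref{cor:cover}(i) hold for $\pi_n^{(m)}$ with this additional error.
\end{corollary}
\begin{proof}
Apply \eqref{tilt} with $g=\sum_{m<k\le K}W_k(0,\cdot)$, and use Proposition~\ref{prop:size}.
\end{proof}
For balanced designs and fixed $m$, the error vanishes when $d\ll n^{(2m+1)/(2m+2)}$. The flat prior, the squared Jeffreys prior and $\pi_0^{(2)}$ thus reach $n^{1/2}$, $n^{3/4}$ and $n^{5/6}$ respectively.

\subsection{Logistic regression with random design}\label{sec:gauss}
For this model, \cite{kat} proves the BvM when $d^2\ll n$. The linear predictors are unbounded, so we let $J$ grow.
\begin{corollary}\label{cor:gauss}
Let $\psi(\omega)=\log(1+e^\omega)$ and let the $x_i$ be independent $\mathcal N(0,I_d)$. Suppose $|\theta^*|=O(1)$ and $d\le n^{1-\varepsilon}$ for a fixed $\varepsilon>0$. Construct $\pi_0$ with $J=[-b,b]$ and $J'=(-b-1,b+1)$, where $b=(\log n)^{2/3}$. With probability tending to one over the design, for all $q$ and all $q\times d$ matrices $A$,
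\[
\E\big[\TV(A_\#\pi_n,A_\#\gamma^*)\mid X\big]\le n^{o(1)}\sqrt{qd/n}.
\]
\end{corollary}
\begin{proof}
The function $\psi''$ is bounded and holomorphic on the strip $|\mathrm{Im}\,\omega|\le1$, and $\psi''(\omega)\ge e^{-|\omega|}/4$ on $\R$. So Assumption A holds with $L=O(e^b)$, and all our constants are $n^{o(1)}$. By standard Gaussian bounds, with probability tending to one we have $\max_i|x_i^\top\theta^*|=O(\sqrt{\log n})$, $\max_i|x_i|^2=O(d+\log n)$ and $X^\top X\succeq nI/2$. Then $\theta^*\in\Theta^*$ and $h=O((d+\log n)/n)$, so Theorem~\ref{thm:main} applies.
\end{proof}

\section{The critical dimension}\label{sec:sharp}
Consider logistic regression with $J=[-1,1]$ and $n=md$, where each of $e_1,\dots,e_d$ occurs $m$ times as a covariate. Then $h=1/m=d/n$. Let $u=(1/d,\dots,1/d)^\top$, so that $u^\top\theta$ is the average log odds and $\se(u)\asymp n^{-1/2}$.

\begin{example}[The flat prior fails past $\sqrt n$]\label{ex:flat}
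Let every $\theta_j^*$ equal a fixed $\omega\in J\setminus\{0\}$, and let $m\to\infty$. Under the flat prior on $\Theta$ the problem splits into $d$ independent copies of a one-dimensional problem. In each, the posterior mean has the classical bias $-\psi'''(\omega)/(m\psi''(\omega)^2)+o(1/m)$ \cite{hartigan,miyata}. So the posterior mean of $u^\top\theta$ has bias of exact order $d/n$, while its sampling and posterior standard deviations are $O(n^{-1/2})$. If $d^2/n\to\infty$, the coverage of equal-tailed credible intervals tends to zero.
\end{example}

\begin{prop}[Every prior fails past $n/\log n$]\label{prop:lower}
There is an absolute constant $c_1>0$ such that if $n\to\infty$ and $m\le c_1\log n$, then every estimator $\hat T$ satisfies
\[
\sup_{\theta^*\in\Theta^*}\PP\big(|\hat T-u^\top\theta^*|\ge n^{-1/4}\big)\ge\tfrac12-o(1).
\]
Consequently, with $A=u^\top$, the posterior $\tilde\pi_n$ of any prior, even a data-dependent one, satisfies $\sup_{\theta^*\in\Theta^*}\E\,\TV(A_\#\tilde\pi_n,A_\#\gamma^*)\ge\frac14-o(1)$.
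\end{prop}
\begin{proof}
Let $M\in\{m+1,m+2\}$ be odd, and put $p_l=\frac13+\frac l{3M}$ for $0\le l\le M$. The function $f(p)=\log(p/(1-p))$ maps these points into $J$. Let $\nu_0$ and $\nu_1$ put mass $2^{1-M}\binom Ml$ on $p_l$ for even and odd $l$ respectively. Their difference is an $M$th finite difference, so they have the same moments up to order $m$. If the $d$ success probabilities are drawn independently from $\nu_0$, or from $\nu_1$, the data therefore have the same law.

Since $M$ is odd, $f^{(M)}(p)=(M-1)!\,(p^{-M}+(1-p)^{-M})\ge(M-1)!$. For small $c_1$ this gives
\[
|\nu_1(f)-\nu_0(f)|\ge2^{1-M}(3M)^{-M}(M-1)!\ge e^{-O(m)}\ge n^{-1/5}.
\]
For one $k\in\{0,1\}$, we have $|\hat T-\nu_k(f)|\ge n^{-1/5}/2$ with probability at least $1/2$. Under the corresponding product prior, $u^\top\theta^*$ has mean $\nu_k(f)$ and standard deviation at most $d^{-1/2}=o(n^{-1/4})$. This proves the first claim.

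For the second, take $\hat T$ to be a posterior median. With probability $\frac12-o(1)$ the posterior then puts mass at least $\frac12$ at distance $n^{-1/4}$ or more from $u^\top\theta^*$. The expected mass of that set under $\gamma^*$ is $o(1)$.
\end{proof}

\appendix

\section{Proofs from Section~\ref{sec:prior}}

\subsection{Proof of Proposition~\ref{prop:size}}\label{app:size}
\begin{lemma}\label{lem:chain}
Let $T$ and $M$ be multilinear maps with values in $\CC^{d\times d}$. Let $\mathbf v$ and $\mathbf w$ denote disjoint lists of arguments.
\begin{enumerate}
\item[(i)] The map $T[\mathbf v]M[\mathbf w]$ has chain norm at most $\|T\|_\ch\|M\|_\ch$.
\item[(ii)] The map $\sum_{a,b}M[\mathbf w]_{ab}\,T[e_a,e_b,\mathbf v]$ has chain norm at most $h\|T\|_\ch\|M\|_\ch$.
\item[(iii)] If $T$ is linear and $M$ is a matrix, then $|\sum_aT[e_a]Me_a|\le\sqrt{dh}\,\|T\|_\ch\|M\|$.
\end{enumerate}
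\end{lemma}
\begin{proof}
It suffices to treat chains, for which (i) is clear. Every link satisfies $\sum_aD(e_a)^2\preceq hI$. Hence $R_D=\sum_aD(e_a)\otimes e_a^\top$ has norm at most $\sqrt h$.

The transpose of a chain is a chain. So in (ii) we may assume $T[e_a,e_b,\mathbf v]=T_1D(e_a)T_2D'(e_b)T_3$, where the $T_l$ are products of contractions and of links in $\mathbf v$. The map in question equals
\[
T_1\,R_D\,(T_2\otimes I)(I\otimes M[\mathbf w])\,R_{D'}^\top\,T_3.
\]
A link tensored with an identity is a link, so this is $h$ times a chain.

For (iii), write $T[v]=A_0D(v)A_1$. The sum is $A_0R_D$ applied to $\sum_aA_1Me_a\otimes e_a$, a vector of length at most $\sqrt d\,\|M\|$.
\end{proof}

Let $Q$ be the Hessian of a function and put $P=(I+tQ)^{-1}$. Then $\partial_a\Lambda_t(Q)=\frac12\tr[P^2\partial_aQ]$. Differentiating again and using the symmetry of derivative tensors, we get
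\begin{equation}\label{dLambda}
\nabla\Lambda_t(Q)=\tfrac12\sum_a(\partial_aQ)P^2e_a,\qquad
\nabla^2\Lambda_t(Q)=\sum_{a,b}(P^2)_{ab}\big[\tfrac12\partial_a\partial_bQ-t(\partial_aQ)P(\partial_bQ)\big].
\end{equation}

We treat the two flows together, and let $Q$ be $\nabla^2U^\epsilon$ or $\nabla^2W^\epsilon$. Define the \emph{age} of a time by $\bar t=|t|$ for the first flow ($t\in\cT$), and by $\bar t=2-t$ for the second ($t\in[0,1]$). By \eqref{flow}, $Q-Q_0$ is the integral of $\epsilon\nabla^2\Lambda(Q)$, times a factor of modulus one, along a path on which the age grows at unit speed from $0$.

Fix $\theta\in\Theta$. To a series $A=\sum\epsilon^kA_k$ of matrix-valued functions of time and position, associate the scalar series $\hat A=\sum_{k,j}a_{kj}\tau^kw^j$. Here $a_{kj}\in[0,\infty]$ is the least number such that
\[
\|\nabla^jA_k(\theta)\|_\ch\le a_{kj}\,j!\,(h\bar t)^k\qquad\text{at all times}.
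\]
Inequalities between scalar series are understood coefficientwise. Leibniz's rule, Lemma~\ref{lem:chain} and \eqref{dLambda} give $\widehat{AA'}\le\hat A\hat A'$ and
\begin{equation}\label{major}
\widehat{Q-Q_0}\le C\int_0^\tau\big[\hat P^2\partial_w^2\hat Q+\hat P^3(\partial_w\hat Q)^2\big]\le C\int_0^\tau\partial_w^2\big[\hat P^2\hat Q+\hat P^3\hat Q^2\big].
\end{equation}
For $\alpha,\beta>0$ and a scalar series $f=\sum f_{kj}\tau^kw^j$ with nonnegative coefficients, put
\[
[f]_m=\sum_{k\le m}\sum_{j\ge0}f_{kj}\frac{k!\,j!}{(2k+j)!}\alpha^k\beta^j.
\]
The inequality $\binom k{k_1}\binom j{j_1}\le\binom{2k+j}{2k_1+j_1}$ gives $[fg]_m\le[f]_m[g]_m$. Evaluation on monomials gives $[\int_0^\tau\partial_w^2f]_{m+1}\le\alpha\beta^{-2}[f]_m$.

Let $\bar Q=Q_0(\theta)$, regarded as constant in space, and let $\bar P=(I+t\bar Q)^{-1}$. Let $\kappa=16L^2$, which bounds $|t|$ and $\|\bar P\|$ at all times. Since $\|\nabla^jQ_0\|_\ch\le C^jj!$, we can choose $\beta$ so that $[\widehat{Q_0-\bar Q}]_0\le1/(4\kappa^2)$. We claim that, for small $\alpha$,
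\[
[\widehat{Q-Q_0}]_m\le1/(4\kappa^2)\qquad\text{for all }m.
\]
For $m=0$ the left side is zero. If the claim holds for $m$, then $[\hat Q]_m\le2$, and the expansion $P=\sum_l(-t\bar P(Q-\bar Q))^l\bar P$ gives $[\hat P]_m\le2\kappa$. By \eqref{major}, $[\widehat{Q-Q_0}]_{m+1}\le C\alpha\beta^{-2}\kappa^3$. A small choice of $\alpha$, independent of $m$, closes the induction.

Since $(2k+j)!/(k!\,j!)\le3^{2k+j}k!$, the $(k,j)$ coefficients of $\hat Q$ and $\hat P^2$ are at most $C^{1+k+j}k!$. Ages are bounded, so this proves the first inequality of the proposition. By \eqref{dLambda} and Lemma~\ref{lem:chain}(iii), the coefficient of $\epsilon^{k-1}$ in $\nabla\Lambda_t(Q)$ has length at most
\[
\sqrt{dh}\,C^kh^{k-1}\sum_{k_1+k_2=k-1}k_1!\,k_2!\le\sqrt{d/h}\,(Ch)^kk!.
\]
Integration in time proves the second.\qed

\subsection{Proof of Proposition~\ref{prop:mart}}\label{app:mart}
We first record a change of variables. Given $V(t,a)$ with $I+t\nabla^2V$ invertible, put
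\begin{equation}\label{moreau-def}
y=a+t\nabla V(t,a),\qquad v(t,y)=V(t,a)+\tfrac t2|\nabla V(t,a)|^2.
\end{equation}
The chain rule gives
\begin{equation}\label{moreau}
\nabla v=\nabla V,\qquad \nabla^2v=\nabla^2V(I+t\nabla^2V)^{-1},\qquad \partial_tv=\partial_tV-\tfrac12|\nabla v|^2,
\end{equation}
where $v$ is evaluated at $(t,y)$ and $V$ at $(t,a)$. In particular $\frac12\Delta v=\Lambda_t(\nabla^2V)$.

\emph{Step 1: the residual.} Let $R=\partial_tW-\Lambda_t(\nabla^2W)$. By \eqref{flow}, $-R$ is the sum of the Taylor coefficients of order greater than $K$ of the function
\[
\epsilon\mapsto\epsilon\,\Lambda_t\Big(\sum_{k\le K}\epsilon^k\nabla^2W_k\Big).
\]
By \eqref{trunc} and \eqref{dLambda}, this function is holomorphic on $|\epsilon|\le e$, where it and its $\theta$-gradient are bounded by $Cd$. Cauchy's estimates give $|R|+|\nabla R|\le Cde^{-K}$, which is negligible.

\emph{Step 2: the process.} Let $\Phi_r(a)=a+(1-r)\nabla W(1-r,a)$. Then $\Phi_0(\phi)=s$ and $\Phi_1$ is the identity. The Jacobian of $\Phi_r$ is symmetric and lies between $I/(2L)$ and $2I$. So $\Phi_r$ is a diffeomorphism of $\Theta$ onto an open set, with $2L$-Lipschitz inverse. Define $v$ by \eqref{moreau-def} with $V=W$. Then
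\begin{equation}\label{hjb}
\partial_tv=\tfrac12\Delta v-\tfrac12|\nabla v|^2+R.
\end{equation}
Put $m_r(y)=\min\{4L|\Phi_r^{-1}(y)-\phi|_X,\,2\}$ on $\Phi_r(\Theta)$, and $m_r(y)=2$ elsewhere. The set $\{|a-\phi|_X\le1/(2L)\}$ is a compact subset of $\Theta$. Hence $m_r(y)$ is jointly continuous, and $C$-Lipschitz in $y$.

Let $\WW$ be the law of a Brownian path $(y_r)_{r\le1}$ started at $s$. Define
\[
T=1\wedge\inf\{r:m_r(y_r)=2\},\qquad a_r=\Phi_r^{-1}(y_r)=y_r-(1-r)\nabla v(1-r,y_r)\quad(r\le T).
\]
Up to time $T$ all derivatives of $v$ are bounded along the path. By It\^o's formula and \eqref{hjb},
\begin{equation}\label{girsanov}
\frac{d\QQ}{d\WW}:=\exp\Big(-\int_0^T\nabla v^\top dy-\frac12\int_0^T|\nabla v|^2dr\Big)=\exp\Big(v(1,s)-v(1-T,y_T)-\int_0^TR\,dr\Big).
\end{equation}
By Girsanov's theorem, $B_r=y_r-s+\int_0^{r\wedge T}\nabla v$ is a Brownian motion under the probability measure $\QQ$. The gradient of \eqref{hjb} gives $d(\nabla v)=\nabla^2v\,dB-\nabla_yR\,dr$ before $T$. Therefore
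\[
da_r=P_r\,dB_r+(1-r)P_r\nabla R(1-r,a_r)\,dr,
\]
and the drift is negligible. Let $\chi=\min\{1,\,2-\sup_rm_r(y_r)\}\in[0,1]$. Each $x_i^\top a_r$ has quadratic variation at most $Ch$. The exponential martingale inequality and a union bound give
\begin{equation}\label{exit}
\QQ(T<1)\le\QQ(\chi<1)\le2ne^{-c/h}.
\end{equation}

\emph{Step 3: the endpoint.} On $\{\chi>0\}$ we have $T=1$, $y_1=a_1\in\Theta$ and $v(0,y_1)=W(0,y_1)$. Write $\pi=\pi(\cdot\mid s)$. By \eqref{post} and \eqref{girsanov}, there is a number $\kappa_s>0$ such that
\begin{equation}\label{compare}
\E_\QQ G=\kappa_s\,e^{O(\eta)}\int\E_\WW[G\mid y_1=\theta]\,\pi(d\theta)
\end{equation}
for every path functional $G\ge0$ that vanishes on $\{\chi=0\}$. Let $f(\theta)=\E_\WW[\chi\mid y_1=\theta]$. Take for $G$ the product of $\chi$ and the indicator of an event for $y_1$, and use \eqref{exit}. This shows that $\kappa_s\pi(f)=1+O(\eta)$, and that the $\QQ$-law of $a_T$ is within $\eta$ of $f\pi/\pi(f)$.

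It remains to show that $f$ is nearly constant under $\pi$. Given $y_1=\theta$, the path is $(1-r)s+r\theta$ plus a Brownian bridge. For each bridge, $\chi$ is a $C$-Lipschitz function of $\theta$, and its gradient vanishes almost everywhere on $\{\chi=0\}\cup\{\chi=1\}$. Thus $|\nabla f(\theta)|\le C\,\WW(0<\chi<1\mid y_1=\theta)$ for almost every $\theta$. By \eqref{cheeger} and \eqref{compare},
\[
\TV\big(f\pi/\pi(f),\,\pi\big)\le C\,\frac{\pi(|\nabla f|)}{\pi(f)}\le C\,\QQ(0<\chi<1)\le\eta.
\]
All the objects above are explicit measurable functions of $\phi$ and the path.\qed

\section{Proofs from Section~\ref{sec:bvm}}\label{app:B}
Put $\zeta=S-\nabla\Psi(\theta^*)$ and $w=(\zeta,Z)$. Recall $t(z)$ and $\rho$ from \eqref{tz}, and let $\sigma(z)=z(1-z^2)\sqrt{2-z^2}$. The functions $t$ and $\sigma$ are holomorphic on $|z|\le\rho^3$, and
\[
\sigma^2=t(1-t),\qquad t(0)=\sigma(0)=0,\qquad t(1)=1,\qquad \sigma(1)=0.
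\]
Consider the equation
\begin{equation}\label{root}
\xi+t\big[\nabla U(t,\theta^*+\xi)-\nabla U_0(\theta^*)\big]=t\zeta+\sigma Z,\qquad t=t(z),\quad\sigma=\sigma(z).
\end{equation}
At $z=1$ it says that $\phi=\theta^*+\xi$ solves $\phi+\nabla U(1,\phi)=S$. We solve it as a formal series $\xi=\sum_{k\ge1}z^k\xi_k(w)$, and we shall take $\phi=\theta^*+\sum_{k\le K}\xi_k(w)$.

Let $Q^*=F-I$ and $P_*=(I+tQ^*)^{-1}$. Taylor expansion at $\theta^*$ turns \eqref{root} into
\[
\xi=P_*(t\zeta+\sigma Z)+g(z)+\sum_{j\ge1}T_j(z)[\xi,\dots,\xi]\,\xi.
\]
Here $g$ is deterministic, $T_j$ has $j-1$ arguments, and
\[
T_1=-tP_*\big(\nabla^2U(t,\theta^*)-Q^*\big),\qquad T_j=-\frac t{j!}P_*\nabla^{j-1}(\nabla^2U)(t,\theta^*)\quad(j\ge2).
\]
Let $\ell_k(w)$, $g_k$ and $T_{j,k}$ be the coefficients of $z^k$ in $P_*(t\zeta+\sigma Z)$, $g$ and $T_j$. All three vanish for $k=0$. So
\begin{equation}\label{recursion}
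\begin{gathered}
\xi_k=\ell_k+g_k+N_k(\xi_1,\dots,\xi_{k-1}),\\
N_k(v_1,\dots,v_{k-1})=\sum_{j\ge1}\ \sum_{k_0+\dots+k_j=k}T_{j,k_0}[v_{k_1},\dots,v_{k_{j-1}}]\,v_{k_j},
\end{gathered}
\end{equation}
where all $k_l\ge1$. Each summand is symmetric in its $j$ vectors. By induction, $\xi_k$ is a polynomial in $w$ of degree at most $k$, with real coefficients.

Put $b_k=\rho^{-2k}k^{-2}$. Then $\rho^{-3k}\le Cb_k$ and $\sum_{k_1+k_2=k}b_{k_1}b_{k_2}\le7b_k$. Cauchy's estimates on $|z|=\rho^3$ and \eqref{trunc} give
\begin{equation}\label{coef}
\mathrm{Lip}(\ell_k)\le C_2b_k,\qquad \|T_{1,k}\|\le Chb_k,\qquad \|T_{j,k}\|_\ch\le C^jb_k.
\end{equation}
We have no useful bound on $|g_k|_X$. None is needed, because $g_k$ exactly cancels the mean of $N_k$.

\subsection{The series is centered}
\begin{lemma}\label{lem:centered}
$\E\,\xi_k(w)=0$ for $1\le k\le K$.
\end{lemma}
\begin{proof}
Since $U_k=O(t^k)$, the full sum $V(t,a)=\sum_{k\ge0}U_k(t,\theta^*+a)-U_0(\theta^*)$ is a well-defined formal power series in $(t,a)$. By \eqref{flow}, it satisfies $\partial_tV=-\Lambda_t(\nabla^2V)$. Using the full sum in place of $U$ in \eqref{root} does not change $\xi_1,\dots,\xi_K$. The equation then reads
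\[
\xi+t\nabla V(t,\xi)=\mathsf y,\qquad \mathsf y:=t(S-\theta^*)+\sigma Z.
\]
Define the formal series $v(t,y)$ by \eqref{moreau-def}, so that $\xi=\mathsf y-t\nabla v(t,\mathsf y)$. By \eqref{moreau}, $G=e^v$ satisfies $\partial_tG=-\frac12\Delta G$. Hence
\begin{equation}\label{heat}
e^{t\Delta/2}G(t,\cdot)=G(0,\cdot)=e^{V(0,\cdot)}.
\end{equation}

We claim that for every formal series $f(t,y)$,
\begin{equation}\label{formal-density}
\E f(t,\mathsf y)=\big[e^{t\Delta/2}(fG)\big]_{y=0}.
\end{equation}
Both sides are read as series in $z$, with expectations taken coefficientwise. Both are linear over series in $t$, and both send a monomial of degree $j$ in $y$ to $O(z^j)$. So it suffices to check the generating function $f=e^{\lambda^\top y}$. Since $\sigma^2=t(1-t)$, the left side is
\[
\exp\Big(\Psi(\theta^*+t\lambda)-\Psi(\theta^*)-t\lambda^\top\theta^*+\tfrac12t(1-t)|\lambda|^2\Big)=\exp\Big(V(0,t\lambda)+\tfrac t2|\lambda|^2\Big).
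\]
By the Gaussian shift formula, the right side is $e^{t|\lambda|^2/2}[e^{t\Delta/2}G]_{y=t\lambda}$. The two agree by \eqref{heat}.

Now take $f=\nabla v$ in \eqref{formal-density}. Then $fG=\nabla G$, so \eqref{heat} gives $\E\nabla v(t,\mathsf y)=\nabla U_0(\theta^*)$. Also $\E\,\mathsf y=t\nabla U_0(\theta^*)$. Hence $\E\xi=0$.
\end{proof}

\subsection{Complex smoothing of the data}
\begin{lemma}\label{lem:smooth}
On an extended probability space there is a random vector $\tilde w=(\tilde\zeta,Z)\in\CC^d\times\R^d\cong\R^{3d}$, with a Lebesgue density, that has the following properties.
\begin{enumerate}
\item[(i)] $\E[f(\tilde w)\mid w]=f(w)$ for every holomorphic polynomial $f$. In particular $\E f(w)=\E f(\tilde w)$ and $\|f(w)\|_p\le\|f(\tilde w)\|_p$ for $p\ge1$.
\item[(ii)] For Lipschitz $f:\R^{3d}\to\CC$ and $2\le p\le1/h$, $\ \|f(\tilde w)-\E f(\tilde w)\|_p\le C\sqrt p\,\|\nabla f(\tilde w)\|_{2p}$.
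\item[(iii)] There is an absolute constant $C_0$ with the following property. If $m\ge1$, $f\ge0$ is a polynomial on $\R^{3d}$ of degree at most $m$, and $\PP(\cG^c)\le e^{-C_0m}$, then $\E f(\tilde w)\le2\,\E[f(\tilde w)\one_\cG]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take independent standard logistic variables $\alpha_i$ and uniform variables $\beta_i$ on $[-\pi,\pi]$, independent of the data and $Z$. For a constant $\kappa$ chosen below, set
\[
\tilde\zeta=\zeta+\kappa\sum_i\big(\alpha_i+\sqrt{-1}\,\beta_i\big)x_i.
\]
The moment generating functions of $\alpha_i$ and $\sqrt{-1}\,\beta_i$ are $\pi\lambda/\sin(\pi\lambda)$ and its reciprocal. So all moments of positive order of their sum vanish, which gives (i).

We next show that $\tilde w$ is log-concave. Put $\varepsilon=(Y_i-\E Y_i)/\kappa$. The logistic density $\varphi$ satisfies $\varphi\le\frac14$, $|(\log\varphi)'|\le1$ and $(\log\varphi)''=-2\varphi$. Thus
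\[
e^{-|\varepsilon|}\le\frac{\varphi(x-\varepsilon)}{\varphi(x)}\le e^{|\varepsilon|},\qquad |(\log\varphi)'(x-\varepsilon)-(\log\varphi)'(x)|\le2\varphi(x)|\varepsilon|e^{|\varepsilon|}.
\]
The density of $\varepsilon+\alpha_i$ is $\bar\varphi(x)=\E\varphi(x-\varepsilon)$. Under the weights $\varphi(x-\varepsilon)/\bar\varphi(x)$, its second logarithmic derivative is the mean of $(\log\varphi)''(x-\varepsilon)$ plus the variance of $(\log\varphi)'(x-\varepsilon)$. Therefore
\[
\bar\varphi\cdot(\log\bar\varphi)''\le\varphi^2\big(-2\,\E e^{-2|\varepsilon|}+\E\varepsilon^2e^{3|\varepsilon|}\big).
\]
Since $\psi''\le1$ on $J'$, we have $\E e^{|Y_i-\E Y_i|/(2L)}\le3$. So the right side is negative when $\kappa$ is a large absolute multiple of $L$. Then $\tilde w$ is a surjective linear image of a product of log-concave densities, and has a log-concave density.

For log-concave measures, every polynomial of degree at most $m$ satisfies $\|f\|_2\le A^m\|f\|_1$, with $A$ absolute \cite[Theorem 7]{cw}. The Cauchy--Schwarz inequality then gives (iii).

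For (ii), write $\varepsilon+\alpha_i$ as an increasing function of a standard Gaussian $G_i$. A log-concave density of bounded variance is bounded below at each point by a constant times the smaller of the two tail probabilities \cite{bobkov}. By Mills' ratio, the increasing function has derivative at most $C(1+|G_i|)$. Each $\beta_i$ is a Lipschitz function of a Gaussian. So $\tilde w$ is a function of a standard Gaussian vector, and its Jacobian has squared norm at most $C(1+\|\Sigma\|)$, where $\Sigma=\sum_iG_i^2x_ix_i^\top$.

For independent symmetric random matrices, $\E\tr e^{\sum H_i}\le\tr e^{\sum\log\E e^{H_i}}$ \cite{tropp}. With $H_i=G_i^2x_ix_i^\top/(4h)$ we have $\log\E e^{H_i}\preceq x_ix_i^\top/(2h)$. Hence $\E e^{\|\Sigma\|/(4h)}\le de^{1/(2h)}$, and the $L^p$ norm of $\|\Sigma\|$ is at most $C(1+h\log d+hp)\le C$. Now (ii) follows from the Gaussian inequality $\|f-\E f\|_p\le C\sqrt p\,\|\nabla f\|_p$ \cite{pisier} and H\"older's inequality.
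\end{proof}

\subsection{Proof of Proposition~\ref{prop:center}}\label{app:center}
Part (i) is Lemma~\ref{lem:centered}. In Steps 1--3 all functions are evaluated at $\tilde w$, and $u\in\R^d$ is a unit vector.

\emph{Step 1: a Lipschitz version of the recursion.} Let $\delta\le1/(8L)$ be a small constant. Define recursively
\[
\tilde N_k=N_k(v_1,\dots,v_{k-1}),\qquad \tilde\xi_k=\ell_k+g_k+\tilde N_k,
\]
where $v_l$ is the Euclidean projection of $\tilde\xi_l$ onto the convex set $\{v\in\CC^d:|v|_X\le\delta b_l\}$. By symmetry, almost everywhere
\begin{equation}\label{jac}
\nabla\tilde N_k=\sum_{j\ge1}j\sum_{k_0+\dots+k_j=k}T_{j,k_0}[v_{k_1},\dots,v_{k_{j-1}}]\,\nabla v_{k_j}.
\end{equation}
Suppose $\mathrm{Lip}(\tilde\xi_l)\le2C_2b_l$ for $l<k$. Projections are $1$-Lipschitz, so \eqref{chain-sup} and \eqref{coef} give
\[
\mathrm{Lip}(\tilde N_k)\le2C_2b_k\Big(7Ch+\sum_{j\ge2}j(7C)^j\delta^{j-1}\Big)\le C_2b_k
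\]
when $\delta$ and $h$ are small. Hence $\mathrm{Lip}(\tilde\xi_k)\le2C_2b_k$ for all $k$. We also take $\delta\le1/(4C)$, with $C$ the constant in \eqref{trunc}. This fixes $\delta$.

\emph{Step 2: the projections are rarely active.} Let $\cG_k$ be the event that $|\tilde\xi_l|_X\le\delta b_l$ for all $l\le k$. On $\cG_{k-1}$ we have $\tilde\xi_k=\xi_k$. We show by induction that
\begin{equation}\label{good}
\PP(\cG_k^c)\le kn\,e^{-c_2/h}\le e^{-3C_0K}\qquad(0\le k\le K).
\end{equation}
Assume this for $k-1$, and let $\bar m=\E u^\top\tilde\xi_k$. The polynomial $u^\top\xi_k$ has mean zero by Lemmas~\ref{lem:centered} and~\ref{lem:smooth}(i). Parts (iii) and (ii) of Lemma~\ref{lem:smooth} then give
\[
|\bar m|^2\le\E|u^\top\xi_k-\bar m|^2\le2\,\E|u^\top\tilde\xi_k-\bar m|^2\le Cb_k^2.
\]
Using (ii) again, with $u=x_i/|x_i|$ when $x_i\ne0$, we get
\begin{equation}\label{xi-mom}
\|x_i^\top\tilde\xi_k\|_p\le C_3\sqrt{ph}\,b_k\qquad(2\le p\le1/h).
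\end{equation}
The constant $C_3$ does not depend on $k$ or $c_0$. Put $c_2=\min\{1,(\delta/(eC_3))^2\}$. Markov's inequality with $p=c_2/h$ and a union bound over $i$ give the first inequality in \eqref{good}. We now fix
\[
c_0=\min\Big\{\frac16,\ \frac1{2eC_1},\ \frac{c_2}{6C_0}\Big\}.
\]
The second inequality in \eqref{good} then holds, because $Kn\le n^2\le e^{c_2/(2h)}$ by \eqref{cond}.

By \eqref{good} and Lemma~\ref{lem:smooth}(iii), for $k\le K$ and even $p\ge2$ with $pk\le3K$,
\begin{equation}\label{mom1}
\E|x_i^\top\xi_k|^p\le2(\delta b_k)^p.
\end{equation}

\emph{Step 3: the nonlinear part.} Let $2\le p\le3K$ and $l\le K$. We have $|x_i^\top v_l|\le|x_i^\top\tilde\xi_l|+\delta b_l\one_{\cG_K^c}$, and $\PP(\cG_K^c)^{1/(2p)}\le e^{-c/(ph)}\le C\sqrt{ph}$. With \eqref{xi-mom}, this gives $\|x_i^\top v_l\|_{2p}\le C\sqrt{ph}\,b_l$.

Consider a chain multiplied on the left by $u^\top$. Its leftmost link acts on a deterministic row vector $a^\top$ with $|a|\le1$, and $|a^\top D(v_l)|^2=\sum_m|a_m|^2|x_{i_m}^\top v_l|^2$. By Minkowski's inequality, $\|a^\top D(v_l)\|_{2p}\le C\sqrt{ph}\,b_l$. Each remaining link $D(v_{l'})$ has norm at most $\delta b_{l'}$. Inserting these bounds in \eqref{jac}, we obtain
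\[
\|\nabla(u^\top\tilde N_k)\|_{2p}\le Cb_k\Big(h+\sqrt{ph}\sum_{j\ge2}j(7C)^j\delta^{j-2}\Big)\le C\sqrt{ph}\,b_k.
\]
By Lemma~\ref{lem:smooth}(ii), $\|u^\top(\tilde N_k-\E\tilde N_k)\|_p\le Cp\sqrt h\,b_k$.

The polynomial $f=u^\top(N_k(\xi_1,\dots,\xi_{k-1})-\E\tilde N_k)$ agrees with $u^\top(\tilde N_k-\E\tilde N_k)$ on $\cG_K$. Moreover $f-\E f=u^\top(\xi_k-\ell_k)$, since $\xi_k$ and $\ell_k$ are centered. Apply Lemma~\ref{lem:smooth}(iii) to $|f|^p$. For $k\le K$ and even $p\ge2$ with $pk\le3K$, this yields
\begin{equation}\label{mom2}
\|u^\top(\xi_k-\ell_k)\|_p\le Cp\sqrt h\,b_k.
\end{equation}

By Lemma~\ref{lem:smooth}(i), both \eqref{mom1} and \eqref{mom2} remain true at the actual data $w$. From now on everything is evaluated at $w$.

\emph{Step 4: proof of (ii).} Let $\cE$ be the event that
\[
|\zeta|+|Z|\le\rho^{K/2}\qquad\text{and}\qquad |\xi_k|_X\le\delta\rho^kb_k\quad\text{for all }k\le K.
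\]
Apply Markov's inequality to \eqref{mom1}, with $p$ the least even integer such that $pk\ge K$. This gives $\PP(\cE^c)\le(2Kn+Cd)\rho^{-K}$, which is negligible.

On $\cE$, the polynomial $\xi^K(z)=\sum_{k\le K}z^k\xi_k$ satisfies $|\xi^K(z)|_X\le2\delta$ for $|z|\le\rho$, and hence $|\xi^K(z)|\le\sqrt n$. By \eqref{chain-sup} and \eqref{trunc}, the Taylor series of $\nabla U(t,\theta^*+\xi)$ converges uniformly for $t\in\cT$ and $|\xi|_X\le2\delta$. For real $\xi$ it converges to the function, since \eqref{trunc} holds throughout $\Theta$.

Substitute $\xi^K(z)$ into \eqref{root}. The difference of the two sides is holomorphic on $|z|\le\rho$, is bounded there by $C(\sqrt n+\rho^{K/2})$, and vanishes to order $K+1$ at $z=0$. By the Schwarz lemma, its value at $z=1$ is negligible. That value is $\phi+\nabla U(1,\phi)-S$. Finally, $|\phi-\theta^*|_X\le2\delta\le1/(4L)$.

\emph{Step 5: proof of (iii).} Since $\sum_{k\ge1}\ell_k=F^{-1}\zeta$,
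\[
\phi-\theta^\circ=\sum_{k\le K}(\xi_k-\ell_k)-\sum_{k>K}\ell_k.
\]
The last sum has negligible $L^2$ norm by \eqref{coef}. In particular, its length exceeds $\sqrt h$ with negligible probability. The $L^2$ bound in (iii) follows from \eqref{mom2} with $p=2$.

For the tail, fix $1\le\lambda'\le K$. For each $k\le K$, let $p$ be the least even integer with $pk\ge\lambda'$. Then $p\le3\lambda'$ and $\lambda'/2+k\le pk\le3K$. By \eqref{mom2},
\[
\PP\big(|u^\top(\xi_k-\ell_k)|>C\lambda'\sqrt h\,\rho^kb_k\big)\le\rho^{-pk}\le\rho^{-\lambda'/2-k}.
\]
Sum over $k$, use $\sum_k\rho^kb_k\le2$, and put $\lambda=\frac12\lambda'\log\rho$.

\emph{Step 6: proof of (iv).} The variable $x_i^\top F^{-1}\zeta$ is a linear combination of the independent subexponential variables $Y_j-\E Y_j$. Its coefficients are at most $Ch$ in absolute value, and their squares sum to at most $Ch$. Bernstein's inequality and (iii) give
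\[
\PP\big(\one_\cE|x_i^\top(\phi-\theta^*)|>C\sqrt{\lambda h}\big)\le Ce^{-\lambda}\qquad(1\le\lambda\le c/h).
\]
After increasing $C$, the event is empty for $\lambda>c/h$, by (ii). Integrating the tail proves (iv).\qed

\end{document}
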